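\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cc}{\mathbf c}
\newcommand{\LL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Exact formulas for Liouville quantum gravity geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P:[0,1]\to\C$ be the Liouville quantum gravity (LQG) geodesic from $0$ to $1$ for the whole-plane Gaussian free field, run at constant LQG speed. We prove that for every matter central charge $\cc\le 1$,
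\[
\E\int_0^1\Big(P(t)-\frac12\Big)^2dt=\frac1{12}+\frac1{6(26-\cc)} .
\]
This belongs to a family of exact formulas which covers every $\cc<25$, including the supercritical phase, once logarithmic singularities are allowed. Up to an explicit order, all holomorphic moments of the geodesic are rational continuations of Selberg averages. The same is true of all Taylor coefficients describing how a moment of the LQG distance responds to a harmonic perturbation of the field. The proof shows that LQG distances satisfy conformal Ward identities.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $h$ be the whole-plane Gaussian free field (GFF), with average zero on the unit circle. For $\xi>0$, the LQG metric $D_h$ is obtained by weighting Euclidean lengths by a regularization of $e^{\xi h}$ and passing to a limit. It was constructed in the subcritical phase in \cite{DDDF,GM-unique}. Ding and Gwynne \cite{DG} proved that it exists and is unique for every $\xi>0$. Its behavior under scaling is governed by an exponent $Q=Q(\xi)>0$, and its \emph{matter central charge} is
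\[
\cc=25-6Q^2 .
\]
The phases $\cc<1$, $\cc=1$ and $\cc\in(1,25)$ are called subcritical, critical and supercritical. For $\cc\le1$ we write $Q=2/\gamma+\gamma/2$ with $\gamma\in(0,2]$, and $d_\gamma=\gamma/\xi$ is the dimension of the metric.

Once the metric has been constructed, one wants to compute with it. For LQG areas and boundary lengths this has been very successful: Liouville conformal field theory gives exact formulas for every $\gamma\in(0,2)$, see, e.g., \cite{KRV-dozz,RZ}. Nothing similar has been available for the metric. Geodesics are known to be confluent \cite{GM-conf}, to differ from Schramm--Loewner evolutions \cite{MQ}, to have Euclidean dimension larger than one \cite{FG}, and to obey zero-one laws \cite{BK}, but these results are qualitative. For $d_\gamma$ there are only bounds unless $\gamma=\sqrt{8/3}$; see \cite{CC} for recent ones. At that special value the Brownian map supplies many intrinsic formulas, which do not describe where a geodesic lies in the plane.

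In this paper we show that an infinite family of observables of the LQG metric can be computed exactly, in all three phases. To our knowledge these are the first exact formulas for the law of an LQG geodesic in the plane, other than consequences of M\"obius symmetry.

\subsection{The geodesic between two fixed points}

\begin{thm}\label{thm-plain}
Assume that $\cc\le1$. Let $P:[0,1]\to\C$ be the $D_h$-geodesic from $0$ to $1$, parametrized proportionally to $D_h$-length. Then $\E[\max|P|^2]<\infty$ and
\begin{equation}\label{eq-plain}
\E\int_0^1\Big(P(t)-\frac12\Big)^2dt=\frac1{12}+\frac1{6(26-\cc)} .
\end{equation}
\end{thm}

The square in \eqref{eq-plain} is the square of a complex number. So the left side is the longitudinal variance of a length-typical point of $P$ minus its transversal variance. It equals $1/12$ for a straight segment, $7/78$ for $\gamma=\sqrt{8/3}$, and $9/100$ for $\gamma=2$. The number $26-\cc=1+6Q^2$ is the central charge of Liouville theory.

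One can also read \eqref{eq-plain} as a formula for the exponent $Q(\xi)$, and hence for $d_\gamma$, in terms of one macroscopic expectation:
\[
Q(\xi)^2=\frac{M}{1-6M},\qquad M=\E\int_0^1P(t)(1-P(t))\,dt .
\]
Our results also bound the transversal fluctuations explicitly in terms of the exponents.

\begin{cor}\label{cor-transversal}
In the setting of Theorem \ref{thm-plain},
\[
\E\int_0^1(\im P(t))^2\,dt\ \ge\ \frac{2Q/\xi-2Q^2-1}{4(26-\cc)} .
\]
\end{cor}

\subsection{Logarithmic singularities and Selberg averages}

From now on $\xi>0$ is arbitrary.

\begin{defn}\label{def-admissible}
For $\alpha_0,\alpha_1,s\in\mathbb R$, let
\[
a=\xi s,\qquad \theta=Q-\alpha_0-\alpha_1-a,\qquad A_i=Q-\alpha_i-\frac a2,\qquad S=A_0+A_1 .
\]
The triple $(\alpha_0,\alpha_1,s)$ is \emph{admissible} if $\alpha_0,\alpha_1<Q$ and $A_0,A_1,\theta>0$. In this case we set
\[
\psi(z)=-\alpha_0\log|z|-\alpha_1\log|z-1|,\qquad \Phi=h+\psi-a\log_+|\cdot|,\qquad
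\wh\E[X]=\frac{\E[D_\Phi(0,1)^sX]}{\E[D_\Phi(0,1)^s]} .
\]
\end{defn}

Up to an additive constant, $\Phi$ under $\wh\E$ is the Liouville field on the sphere with insertions $\alpha_0,\alpha_1,Q+\theta$ at $0,1,\infty$, conditioned on the distance between $0$ and $1$. The triple $(0,0,0)$ gives the ordinary GFF. We write $P:[0,1]\to\C$ for a constant-speed $D_\Phi$-geodesic from $0$ to $1$, and
\[
\mu(g)=\int_0^1g(P(t))\,dt .
\]
We check in Section \ref{sec-local} that these objects are well defined.

The answer is expressed through a finite recursion. Consider real polynomials in variables $p_1,p_2,\dots$, where $p_j$ has degree $j$, and put $p_0=a$. For $k\ge1$ define the operator
\begin{align}\label{eq-W}
W_k={}&\big((k+1)Q-\alpha_0-\alpha_1\big)p_k-(kQ-\alpha_0)p_{k-1}
-\frac12\sum_{i=0}^kp_ip_{k-i}+\frac12\sum_{i=0}^{k-1}p_ip_{k-1-i}\notag\\
&+2\sum_{j\ge1}j\,(p_{j+k}-p_{j+k-1})\frac{\partial}{\partial p_j},
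\end{align}
and let $H=\sum_{k\ge1}kW_k\,\partial/\partial p_k$.

\begin{defn}\label{def-L}
We let $\LL$ be the linear functional on polynomials such that $\LL(1)=1$ and $\LL\circ H=0$. We put $m_n=\LL(p_n)/a$, extended by continuity to $a=0$.
\end{defn}

By Lemma \ref{lem-algebra}, $\LL$ exists and is unique, and its values are rational functions of $Q,\alpha_0,\alpha_1,a$. For instance,
\begin{equation}\label{eq-low}
m_1=\frac{A_0}{S},\qquad m_1-m_2=\frac{A_0A_1(2S+a)}{2S(S^2+QS+1)} .
\end{equation}
By Lemma \ref{lem-selberg}, $m_n$ is the $n$th moment of one particle in the Selberg (or Jacobi) ensemble
\begin{equation}\label{eq-selberg}
w(x)=\prod_{i=1}^Nx_i^{-\gamma\alpha_0/2}(1-x_i)^{-\gamma\alpha_1/2}\prod_{i<j}|x_i-x_j|^{-\gamma^2/2},\qquad x\in[0,1]^N,
\end{equation}
continued rationally to $N=a/\gamma$. It remains real in the supercritical phase, where $\gamma$ is complex.

\begin{thm}\label{thm-moments}
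Let $\xi>0$ and let $(\alpha_0,\alpha_1,s)$ be admissible. For each integer $1\le n\le\theta^2/2$, we have $\wh\E[\max|P|^n]<\infty$ and
\[
\wh\E\int_0^1P(t)^n\,dt=m_n .
\]
\end{thm}

For any $\xi$ and $n$, the hypotheses hold once $\alpha_0,\alpha_1$ are negative enough. They also hold for $\alpha_0=\alpha_1=0$ and $s$ negative enough.

\begin{proof}[Proof of Theorem \ref{thm-plain}, assuming Theorem \ref{thm-moments}]
For the triple $(0,0,0)$ we have $\theta=A_0=A_1=Q\ge2$. By \eqref{eq-low}, the left side of \eqref{eq-plain} equals
\[
\frac14-(m_1-m_2)=\frac14-\frac{Q^2}{1+6Q^2}=\frac1{12}+\frac1{6(1+6Q^2)} .\qedhere
\]
\end{proof}

The weight $s=d_\gamma$ corresponds to $N=1$, and the ensemble becomes a beta distribution.

\begin{cor}\label{cor-beta}
Let $\gamma\in(0,2]$ and suppose that $(\alpha_0,\alpha_1,d_\gamma)$ is admissible. For each polynomial $f\in\C[z]$ of degree at most $\theta^2/2$, we have $\wh\E[\mu(f)]=\E[f(X)]$, where $X$ has the $\mathrm{Beta}(1-\gamma\alpha_0/2,\,1-\gamma\alpha_1/2)$ distribution.
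\end{cor}

\subsection{Ward identities for LQG distances}

Theorem \ref{thm-moments} is the linear part of a statement about distances. Write $B_R$ for the disk of radius $R$ centered at $0$, and $D(\cdot,\cdot;U)$ for the distance along paths in $U$. For a complex polynomial $f(z)=\sum_jt_jz^j$, let
\begin{equation}\label{eq-Z}
Z_R(f)=\E\big[D_{\Phi+2\re f}(0,1;B_R)^s\big] .
\end{equation}
This is a smooth function of the coefficients near $f=0$. For a polynomial $q$ in the variables $p_j$, let $q(\partial)$ and $q(\bar\partial)$ be obtained by substituting $\partial/\partial t_j$ and $\partial/\partial\bar t_j$ for $p_j$.

\begin{thm}\label{thm-ward}
Let $\xi>0$ and let $(\alpha_0,\alpha_1,s)$ be admissible. If $\deg q+\deg\wt q\le\theta^2/2$, then
\[
\lim_{R\to\infty}\frac{q(\partial)\,\wt q(\bar\partial)\,Z_R(0)}{Z_R(0)}=\LL(q)\,\LL(\wt q) .
\]
\end{thm}

So, up to degree $\theta^2/2$, the Taylor series of $Z_R(f)/Z_R(0)$ converges to that of $|\LL(e^{\sum_jt_jp_j})|^2$. This is the holomorphic factorization familiar from conformal field theory, now for a minimum over paths.

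\begin{remark}[Related work]
Conformal Ward identities go back to \cite{BPZ}. Rigorous versions exist for the free field \cite{KM}, for Liouville theory \cite{KRV-ward}, and for conformal restriction measures \cite{FW}. The arguments of \cite{KM,KRV-ward} use explicit expressions for the observables in terms of the field, which we lack for the metric. The relations $\LL\circ W_k=0$ are the loop equations of \eqref{eq-selberg}. Combining such equations into a Calogero--Sutherland type operator like $H$ is a device from \cite{AMOS}. The rational continuation of Jacobi moments was introduced by Fyodorov and Le Doussal \cite{FLD}, who used it in replica predictions for log-correlated fields on an interval. They give closed expressions as sums over partitions.
\end{remark}

Our results have three limitations. They do not give a closed formula for $Q(\xi)$ or $d_\gamma$. They concern holomorphic moments, and for fixed parameters only finitely many of them. Finally, for $\cc>1$ our tail estimate does not reach the second moment for the triple $(0,0,0)$.

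\begin{prob}
Does \eqref{eq-plain} hold for all $\cc<25$, perhaps as a principal value?
\end{prob}

\subsection{Outline}

Apply the map $\phi(z)=z+\epsilon R^{-k}(z^{k+1}-z^k)$, which fixes $0$ and $1$, to the disk $B_R$. We compute its effect on \eqref{eq-Z} in two ways.

First, replacing $B_R$ by $\phi(B_R)$ changes the distance only if the geodesic goes far from the origin. In Section \ref{sec-local} we bound the probability of this by slightly less than $R^{-\theta^2/2}$.

Second, by conformal covariance we may keep the domain fixed and change the field instead. Only the mean and the covariance of the field change, and both changes are harmonic. Their $\epsilon$-derivatives are polynomials. Hence the $\epsilon$-derivative of the expectation is an explicit differential operator applied to $Z_R$.

The first estimate bounds a function of $\epsilon$, whereas we need to bound its derivatives. The second description gives crude bounds on derivatives of all orders, so interpolation closes this gap at almost no cost. This is carried out in Section \ref{sec-core}.

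Conformal covariance is due to Gwynne and Miller \cite{GM-coord} for $\cc<1$. For $\cc\ge1$ it is stated as an expectation in \cite[Section 1.3]{DG}, so we include a proof in Section \ref{sec-cov}.

\section{Preliminaries}

\subsection{Notational conventions}

We write $B_r(z)$ for an open Euclidean disk and $\A_{r_1,r_2}(z)$ for an open annulus, omitting $z$ when $z=0$. The average of $h$ on $\partial B_r(z)$ is $h_r(z)$. For an annulus $\A$, $D(\text{across }\A)$ is the distance between its boundary circles, and $D(\text{around }\A)$ is the infimal length of a loop in $\A$ separating them. Constants $C$ may change from line to line and never depend on $R$.

\subsection{Basic facts about the LQG metric}

By \cite[Theorem 1.8, Proposition 1.9 and Lemma 1.16]{DG}, the following holds when $g$ is a whole-plane GFF plus a continuous function.
\begin{itemize}
\item $D_g$ is a lower semicontinuous length metric, possibly with infinite values. Points at finite distance are joined by a geodesic.
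\item (Locality.) For deterministic open $U$, $D_g(\cdot,\cdot;U)$ is a function of $g|_U$.
\item (Weyl scaling.) Adding a continuous function $u$ to $g$ multiplies the length element by $e^{\xi u}$.
\item (Affine covariance.) For a fixed complex affine map $\phi$, a.s.\ $D_g(\phi(\cdot),\phi(\cdot))=D_{g\circ\phi+Q\log|\phi'|}$.
\end{itemize}
Lower semicontinuity implies that disjoint compact sets lie at positive distance. Locality and Weyl scaling define the metric for a GFF plus a continuous function on a subdomain. The $D_{g+\psi}$-length of a Euclidean-continuous path is the integral of $e^{\xi\psi}$ against $D_g$-length over its part in $\C\setminus\{0,1\}$.

The next lemma is \cite[Proposition 1.8]{Pfe}; see also \cite[Lemma 2.6]{DG} and the discussion after it.

\begin{lem}\label{lem-conc}
Let $K_1,K_2$ be disjoint connected compact sets, not singletons, in a connected open set $U$. Then $D_h(K_1,K_2;U)$ has finite moments of all positive and negative orders. For a fixed annulus $\A$, so do
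\[
r^{-\xi Q}e^{-\xi h_r(z)}D_h(\text{across }z+r\A)\quad\text{and}\quad r^{-\xi Q}e^{-\xi h_r(z)}D_h(\text{around }z+r\A),
\]
whose laws do not depend on $r$ or $z$.
\end{lem}

We also use the following consequence of \cite[Lemma 2.1]{DG}, which is due to Gwynne and Miller.

\begin{lem}\label{lem-annuli}
Fix $0<s_1<s_2$, $z\in\C$, and radii with $r_{j+1}\le s_1r_j/(2s_2)$. Suppose that $F_j$ is an event of probability at least $p>0$, determined by $h|_{\A_{s_1r_j,s_2r_j}(z)}$ modulo additive constant. The probability that none of $F_1,\dots,F_J$ occurs is at most $Ce^{-\lambda J}$. Here $C,\lambda>0$ depend only on $p,s_1,s_2$, and $\lambda$ can be made arbitrarily large by taking $p$ close to $1$.
\end{lem}

\begin{prop}\label{prop-cov}
Let $\xi>0$, let $\phi:U\to V$ be a deterministic conformal map between bounded simply connected domains, and let $g$ be a GFF plus a continuous function on $V$. Almost surely, every path $\pi$ in $U$ satisfies
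\[
\len(\phi\circ\pi;D_g)=\len(\pi;D_{g\circ\phi+Q\log|\phi'|}) .
\]
\end{prop}

For $\cc<1$ this is \cite[Theorem 1.3]{GM-coord}. The general case is proven in Section \ref{sec-cov}.

\subsection{Harmonic perturbations of the GFF}

Let $h^R=h-h_{4R}(0)$. Its covariance on $B_{4R}$ is $\log(4R/|x-y|)$. Weighting by $e^{-ah_{4R}(0)}$ adds $-a\log_+|\cdot|$ to $h$ on $B_{4R}$. So Girsanov's theorem gives
\begin{equation}\label{eq-girsanov}
\E[\mathcal F(\Phi)]=(4R)^{-a^2/2}\,\E[\mathcal F(h^R+\psi)]
\end{equation}
for every integrable functional $\mathcal F$ of the field on $B_{4R}$ such that $\mathcal F(g+b)=e^{ab}\mathcal F(g)$ for constants $b$.

Let $G(x,y)=\log(4/|x-y|)$. In the next lemma, $u$ is a bounded harmonic function on $B_3$, and $K$ is a bounded symmetric kernel on $B_3\times B_3$ which is harmonic in each variable. Both carry the supremum norm.

\begin{lem}\label{lem-gauss}
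For each $p<\infty$ the following holds for $(u,K)$ in a neighborhood of $(0,0)$. The Gaussian field on $B_2$ with mean $u$ and covariance $G+K$ exists. It has a density $\rho_{u,K}$ with respect to the centered field with covariance $G$. The map $(u,K)\mapsto\rho_{u,K}\in L^p$ is smooth, with bounded derivatives of each order. For harmonic polynomials $e,e'$,
\begin{equation}\label{eq-heat}
\partial_K\rho\,[e\otimes e'+e'\otimes e]=\partial_u^2\rho\,[e,e'] .
\end{equation}
\end{lem}

\begin{proof}
The difference between $G$ and the Green's function of $B_2$ is $\log2-\log|1-x\bar y/4|$. Hence the centered field is a zero-boundary GFF plus an independent sum $\sum_j\omega_je_j$. Here the $\omega_j$ are i.i.d.\ standard Gaussians, and the $e_j$ are $\sqrt{\log 2}$ and the real and imaginary parts of $n^{-1/2}(z/2)^n$, $n\ge1$.

The coefficients of $u$ and $K$ in this basis decay geometrically. So $u$ becomes a vector in $\ell^2$ and $K$ a trace class operator, with norms at most $C\|u\|$ and $C\|K\|$. The density is
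\[
\det(I+K)^{-1/2}\exp\Big(\tfrac12\langle\omega,K(I+K)^{-1}\omega\rangle+\langle\omega,(I+K)^{-1}u\rangle-\tfrac12\langle u,(I+K)^{-1}u\rangle\Big).
\]
This expression is holomorphic and bounded in $L^p$ for small complex $(u,K)$. Cauchy's estimates then bound its derivatives. Identity \eqref{eq-heat} is the heat equation for Gaussian densities, and follows by differentiating the formula.
\end{proof}

\section{Localizing the geodesic}\label{sec-local}

Fix an admissible triple. The bounds in this section are uniform over compact sets of admissible triples. Define
\[
\Gamma=D_\Phi(0,1;B_4)^s+D_\Phi(\text{across }\A_{1/4,1/2})^s .
\]
Whatever the sign of $s$, if $U\supset B_4$ and $|u|\le1$ on $B_4$, then
\begin{equation}\label{eq-dom}
D_{\Phi+u}(0,1;U)^s\le C\,\Gamma .
\end{equation}

\begin{lem}\label{lem-Gamma}
There is $\delta>0$ such that $\E[\Gamma^{1+\delta}]<\infty$.
\end{lem}

\begin{proof}
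The second term of $\Gamma$ has all moments by Lemma \ref{lem-conc}, and it dominates the first when $s\le0$. Since $A_0,A_1>0$, it remains to show that $D_\Phi(0,1;B_4)$ has a finite $p$th moment whenever $0<p\xi<2\min_i(Q-\alpha_i)$.

For each dyadic $r\le1/4$, take a near-minimal loop around $\A_{r/2,r}$ and a near-minimal crossing of $\A_{r/4,r}$. Their union connects $0$ to the outermost loop. By Lemma \ref{lem-conc} and H\"older's inequality, the total $D_\Phi$-length of the two paths at scale $r$ has $p$th moment at most
\[
r^{p\xi(Q-\alpha_0)-p^2\xi^2/2+o(1)} .
\]
The exponent is positive, so the sum over $r$ has a finite $p$th moment. Do the same at $1$. Finally, join $\partial B_{1/8}(0)$ to $\partial B_{1/8}(1)$ by a path in $B_3$ which stays at distance $1/16$ from $\{0,1\}$, using Lemma \ref{lem-conc} again.
\end{proof}

For $4\le r_1\le r_2$, define
\[
N(r_1,r_2)=\big\{D_\Phi(\text{across }\A_{r_2,2r_2})\le e^{2\xi}D_\Phi(\text{around }\A_{r_1/2,r_1})\big\}.
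\]
For $R\ge128$, let $E_R'$ be the intersection of the events $N(r,r)$ over $r\in\{8^j\}_{j\ge 1}\cap[8,R/16]$, and let
\[
E_R=N(4,R/4)\cap E_R' .
\]
Suppose that $E_R$ fails and that $u$ is continuous with $|u|\le1$ on $B_{R/2}$. A path from $0$ to $1$ which leaves $B_{R/2}$ crosses all of these annuli. One of the annuli contains a loop whose $D_{\Phi+u}$-length is smaller than the distance across an annulus surrounding it. Following this loop between the first and last visits to it gives a shorter path. Therefore, off $E_R$,
\begin{equation}\label{eq-local}
D_{\Phi+u}(0,1;U)=D_{\Phi+u}(0,1;B_{R/2})\quad\text{for every open }U\supset B_{R/2},
\end{equation}
and all geodesics stay in $B_{R/2}$.

\begin{prop}\label{prop-tail}
There is $\zeta>0$ such that $\E[\Gamma\mathbf 1_{E_R}]\le CR^{-\theta^2/2-\zeta}$.
\end{prop}

\begin{proof}
Let $X=h_4(0)-h_{R/8}(0)$, a centered Gaussian of variance $\log(R/32)$. Define $Y$ by
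\[
e^{\xi Y}=\frac{e^{2\xi}\,e^{-\xi h_4(0)}D_\Phi(\text{around }\A_{2,4})}{R^{-\xi\theta}e^{-\xi h_{R/8}(0)}D_\Phi(\text{across }\A_{R/4,R/2})},
\]
so that $N(4,R/4)=\{X+Y\ge\theta\log R\}$. On $\A_{R/4,R/2}$ we have $\Phi-h=(\theta-Q)\log R+O(1)$. By Lemma \ref{lem-conc}, each exponential moment of $Y$ is thus bounded uniformly in $R$.

The process $t\mapsto h_{e^t}(0)$ is a two-sided Brownian motion, independent of the non-radial part of $h$. The pair $(\Gamma,Y)$ is determined by $h|_{B_4}$ and by $h-h_{R/8}(0)$ outside $B_{R/8}$. Hence it is independent of $X$. Let $\wt{\mathbb P}$ be the probability measure obtained by weighting by $e^{\theta X}$. The law of $(\Gamma,Y)$ is the same under $\wt{\mathbb P}$, and
\begin{equation}\label{eq-tilt}
\E[\Gamma\mathbf 1_{E_R}]\le R^{-\theta^2}\E\big[e^{\theta X}\Gamma e^{\theta Y}\mathbf 1_{E_R'}\big]\le R^{-\theta^2/2}\,\wt\E\big[\Gamma e^{\theta Y}\mathbf 1_{E_R'}\big].
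\end{equation}

Under $\wt{\mathbb P}$, the field $\Phi$ is a GFF plus a deterministic function whose oscillation on each $\A_{r/2,2r}$, $r\ge8$, is bounded by a constant. Hence there is a constant $\Lambda$ such that $\wt{\mathbb P}[E_R']$ is at most the probability that none of the events
\[
\big\{D_h(\text{across }\A_{r,2r})>\Lambda D_h(\text{around }\A_{r/2,r})\big\},\qquad r\in\{8^j\}_{j\ge1}\cap[8,R/16],
\]
occurs. These events all have the same probability. It is positive, by Weyl scaling and the Cameron--Martin theorem applied to a large bump function supported in $\A_{r,2r}$. By Lemma \ref{lem-annuli}, $\wt{\mathbb P}[E_R']$ is bounded by $C$ times a negative power of $R$. Apply H\"older's inequality and Lemma \ref{lem-Gamma} in \eqref{eq-tilt}.
\end{proof}

In particular, a.s.\ $E_R$ fails for all large dyadic $R$. A minimizing sequence of paths from $0$ to $1$ can then be taken in a fixed disk. When parametrized by length, these paths are Euclidean equicontinuous. Length is lower semicontinuous, so a subsequential limit is a geodesic.

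\begin{lem}\label{lem-derivative}
Let $u$ be a smooth real function. Almost surely, $\tau\mapsto\log D_{\Phi+\tau u}(0,1;B_R)$ is differentiable at $0$. Its derivative has modulus at most $\xi\sup_{B_R}|u|$, and off $E_R$ it equals $\xi\mu(u)$ for every choice of the geodesic.
\end{lem}

\begin{proof}
This first variation argument is standard; compare \cite{Cai}. By Weyl scaling the function is Lipschitz with constant $\xi\sup_{B_R}|u|$, so it is differentiable at almost every $\tau$. The laws of $(\Phi+\tau u)|_{B_R}$ are mutually absolutely continuous, so it is a.s.\ differentiable at $0$. Off $E_R$ we can use $P$ as a competitor, which gives
\[
D_{\Phi+\tau u}(0,1;B_R)\le D_\Phi(0,1)\,\mu(e^{\xi\tau u}),
\]
with equality at $\tau=0$. The derivatives of the two sides at $0$ therefore agree.
\end{proof}

Applying this to countably many $u$ shows that $\mu$ is a measurable function of $\Phi$ which does not depend on the choice of $P$.

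\begin{lem}\label{lem-moment-tail}
Let $0\le n\le\theta^2/2$. Then
\begin{equation}\label{eq-moment-tail}
\E\big[\Gamma\,(R^n+\max|P|^n)\mathbf 1_{E_R}\big]\le CR^{-\zeta} .
\end{equation}
Suppose moreover that $(\alpha_0,\alpha_1,0)$ is admissible and that $n\le\theta^2/2$ holds for this triple. If $g$ is continuous and $|g(z)|\le C(1+|z|^n)$, then $s\mapsto\wh\E[\mu(g)]$ is left continuous at $s=0$.
\end{lem}

\begin{proof}
Since $\{\max|P|\ge R/2\}\subset E_R$, we get \eqref{eq-moment-tail} by summing Proposition \ref{prop-tail} over the radii $2^jR$.

For $s\in[-1,0]$ the triple remains admissible and $\theta$ is at least its value at $s=0$. Off $E_R$, the distance and the measure $\mu$ are determined by $\Phi|_{B_R}$. So \eqref{eq-girsanov} applies to $\E[D_\Phi(0,1)^s\mu(g)\mathbf 1_{E_R^c}]$. The field $h^R+\psi$ does not depend on $s$, so this expectation is continuous in $s\in[-1,0]$ by dominated convergence. By \eqref{eq-moment-tail}, it converges uniformly in $s$ as $R\to\infty$. Apply this to $g$ and to the constant function $1$.
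\end{proof}

\section{The core argument}\label{sec-core}

\subsection{Solving the recursion}

\begin{lem}\label{lem-algebra}
If $Q,\theta>0$, there is a unique functional $\LL$ as in Definition \ref{def-L}. Every polynomial $q$ can be written as
\begin{equation}\label{eq-decomp}
q=\LL(q)+Hr,\qquad\deg r\le\deg q .
\end{equation}
The quantities $\LL(q)$ and $m_n$ are rational in $Q,\alpha_0,\alpha_1,a$, with no poles where $Q,\theta>0$.
\end{lem}

\begin{proof}
The operator $H$ does not raise degrees. Its degree-preserving part is
\[
H_0=\sum_{k\ge1}k(kQ+\theta)p_k\frac{\partial}{\partial p_k}-\frac12\sum_{i,j\ge1}(i+j)p_ip_j\frac{\partial}{\partial p_{i+j}}+2\sum_{i,j\ge1}ij\,p_{i+j}\frac{\partial^2}{\partial p_i\partial p_j} .
\]
Take the inner product in which the monomials $\prod_kp_k^{l_k}$ are orthogonal with squared norms $\prod_k(4k)^{l_k}l_k!$. The adjoint of multiplication by $p_k$ is $4k\,\partial/\partial p_k$. It follows that the last two terms of $H_0$ together form an antisymmetric operator. The first term is diagonal, with positive entries in every positive degree. So $\langle H_0r,r\rangle>0$ for non-zero homogeneous $r$ of positive degree, and $H_0$ is invertible in each positive degree.

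By induction on the degree, every $q$ is a constant plus $Hr$ with $\deg r\le\deg q$. The constant is unique, since $Hr$ has the same degree as $r$ when $r$ is not constant. This proves the first two assertions, and Cramer's rule gives the rationality of $\LL(q)$. When $a=0$, evaluation at $p_1=p_2=\dots=0$ annihilates the range of each $W_k$, so $\LL(p_n)=0$. Hence $m_n$ has no pole at $a=0$.
\end{proof}

Let us derive \eqref{eq-low}. The equations $\LL(Hq)=0$ for $q=p_1,p_1^2,p_2$ say that $\LL$ annihilates
\[
Sp_1-aA_0,\qquad Sp_1^2-aA_0p_1+2(p_2-p_1),\qquad (S+Q)p_2-\tfrac12p_1^2-(Q+A_0-\tfrac a2)p_1 .
\]
The first gives $m_1=A_0/S$. The second gives
\begin{equation}\label{eq-variance}
\LL(p_1^2)-\LL(p_1)^2=\frac{2a}{S}(m_1-m_2).
\end{equation}
Substituting in the third gives $(S+Q+1/S)(m_1-m_2)=A_0A_1(S+a/2)/S^2$, which is \eqref{eq-low}.

\begin{lem}\label{lem-selberg}
Let $Q=2/\gamma+\gamma/2$ and $a=N\gamma$ with $N\in\mathbb N$, and substitute $p_j=\gamma\sum_ix_i^j$. The rational function $\LL(q)$ equals the average of $q$ under \eqref{eq-selberg} for generic imaginary $\gamma,\alpha_0,\alpha_1$ which make the exponents in \eqref{eq-selberg} positive. If $N=1$, the same holds for all admissible real parameters.
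\end{lem}

\begin{proof}
Put $v(x)=x^{k+1}-x^k$. Differentiating \eqref{eq-selberg} and using $1+\gamma^2/4=\gamma Q/2$ gives
\[
(W_kq)\,w=2\sum_{i=1}^N\frac{\partial}{\partial x_i}\big(v(x_i)\,q\,w\big).
\]
In both cases the right side integrates to zero. For $N=1$ this uses $1-\gamma\alpha_i/2=\gamma A_i/2>0$. So the average annihilates the range of $H$. It therefore equals $\LL$ whenever $H_0$ is invertible in the relevant degrees. This holds generically, because $\theta$ enters $H_0$ as $\theta$ times the degree.
\end{proof}

Corollary \ref{cor-beta} follows from Theorem \ref{thm-moments} and the case $N=1$.

\subsection{Approximate Ward identities}

By \eqref{eq-girsanov} and Lemma \ref{lem-gauss}, $Z_R$ is smooth near $0$ in any finite set of coefficients. By Weyl scaling, $\partial_{t_0}Z_R=aZ_R$. This is the reason for the convention $p_0=a$.

\begin{prop}\label{prop-approx}
Let $\zeta$ be as in Proposition \ref{prop-tail}. For all $k\ge1$ and all polynomials $q,\wt q$,
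\[
\big|(W_kq)(\partial)\,\wt q(\bar\partial)\,Z_R(0)\big|\le C\,R^{\,k+\deg q+\deg\wt q-\theta^2/2-\zeta/2}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: deforming the domain.} Let $v(z)=z^{k+1}-z^k$ and
\[
V(x,y)=\frac{v(x)-v(y)}{x-y}=\sum_{i+j=k}x^iy^j-\sum_{i+j=k-1}x^iy^j=:\sum_{i,j}V_{ij}x^iy^j .
\]
Fix $m\ge\max(\deg q,\deg\wt q,1)$. For $\epsilon\in\C$ and $\tau\in\C^m$, put $t_j=R^{-j}\tau_j$ and
\[
f(z)=\sum_{j=1}^mt_jz^j,\qquad\phi(z)=z+\epsilon R^{-k}v(z).
\]
The function $R^{-k}V$ is bounded on $B_{3R}\times B_{3R}$, uniformly in $R$. So there is a ball $\mathcal B\subset\C^{m+1}$ around the origin, independent of $R$, on which the following holds. The map $\phi$ is injective on $B_{3R}$, fixes $0$ and $1$, and satisfies $B_{R/2}\subset\phi(B_R)$ and $\phi(B_{3R})\subset B_{4R}$. Also $|2\re f|\le1$ on $B_{4R}$. Define
\[
\mathcal G_R(\epsilon,\tau)=\E\big[D_{\Phi+2\re f}(0,1;\phi(B_R))^s\big].
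\]
By \eqref{eq-dom}, \eqref{eq-local} and Proposition \ref{prop-tail},
\begin{equation}\label{eq-sup}
\sup_{\mathcal B}|\mathcal G_R(\epsilon,\tau)-\mathcal G_R(0,\tau)|\le CR^{-\theta^2/2-\zeta}.
\end{equation}

\emph{Step 2: deforming the field instead.} By \eqref{eq-girsanov}, Proposition \ref{prop-cov} and Weyl scaling,
\[
\mathcal G_R(\epsilon,\tau)=(4R)^{-a^2/2}\,\E\big[\mathcal F(h^R\circ\phi+2\re f_\epsilon)\big],\qquad \mathcal F(g):=D_{g+\psi}(0,1;B_R)^s,
\]
where
\[
f_\epsilon(z)=f(\phi(z))+\frac Q2\log\phi'(z)-\frac{\alpha_0}2\log\frac{\phi(z)}z-\frac{\alpha_1}2\log\frac{\phi(z)-1}{z-1}.
\]
The three logarithms are $\log(1+\epsilon R^{-k}V(z,y))$ with $y=z,0,1$, so $f_\epsilon$ is holomorphic on $B_{3R}$. The covariance of $h^R\circ\phi$ is $\log(4R/|x-y|)+K_\epsilon(x,y)$, where
\[
K_\epsilon(x,y)=-\re\log\big(1+\epsilon R^{-k}V(x,y)\big).
\]
After scaling space by $R^{-1}$, the pair $(2\re f_\epsilon,K_\epsilon)$ is of the type in Lemma \ref{lem-gauss}. It vanishes at the origin of $\mathcal B$, and its derivatives in $(\epsilon,\tau)$ are bounded uniformly in $R$. Shrinking $\mathcal B$ if needed, we get
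\begin{equation}\label{eq-density}
\mathcal G_R(\epsilon,\tau)=(4R)^{-a^2/2}\,\E\big[\mathcal F(h^R)\,\rho_{2\re f_\epsilon,K_\epsilon}\big].
\end{equation}
We have $\mathcal F(h^R)\le Ce^{-ah_{4R}(0)}\Gamma$. By Lemma \ref{lem-Gamma}, its $L^{1+\delta/2}$ norm grows at most polynomially in $R$. Use Lemma \ref{lem-gauss} with the conjugate exponent. We obtain $b>0$ such that for every $l$,
\begin{equation}\label{eq-crude}
\sup_{\mathcal B}|\nabla^l\mathcal G_R|\le C_lR^{b}.
\end{equation}
It is important that $b$ does not depend on $l$.

\emph{Step 3: interpolation.} Suppose that a smooth function $g$ on $\mathcal B$ satisfies $|g|\le\eta$ and $|\nabla^lg|\le\Lambda$, where $\eta\le\Lambda$. On the ball $(\eta/\Lambda)^{1/l}\mathcal B$, its Taylor polynomial of degree $l-1$ is bounded by $C_l\eta$. Hence
\[
|\nabla^jg(0)|\le C_l\,\eta\,(\Lambda/\eta)^{j/l},\qquad j<l .
\]
Apply this to $g=\mathcal G_R(\epsilon,\tau)-\mathcal G_R(0,\tau)$, using \eqref{eq-sup} and \eqref{eq-crude} with $l$ large. Every fixed derivative of $g$ at the origin is $O(R^{-\theta^2/2-\zeta/2})$. Since $\partial_{t_j}=R^j\partial_{\tau_j}$, we obtain
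\begin{equation}\label{eq-small}
\big|q(\partial)\,\wt q(\bar\partial)\,\partial_\epsilon\mathcal G_R(0,0)\big|\le CR^{\deg q+\deg\wt q-\theta^2/2-\zeta/2}.
\end{equation}
Here $\partial_\epsilon$ is the holomorphic Wirtinger derivative.

\emph{Step 4: identifying the derivative.} For a polynomial $g=\sum_jg_jz^j$, write $\partial[g]=\sum_jg_j\partial_{t_j}$. At $\epsilon=0$,
\[
R^k\partial_\epsilon(2\re f_\epsilon)=vf'+\frac12\Big(Qv'-\alpha_0\frac vz-\alpha_1\frac v{z-1}\Big),\qquad R^k\partial_\epsilon K_\epsilon=-\frac12V .
\]
Differentiate \eqref{eq-density} and apply the complex bilinear extension of \eqref{eq-heat}. This gives
\[
2R^k\partial_\epsilon\mathcal G_R(0,\tau)=\bigg(\partial\Big[Qv'-\alpha_0\frac vz-\alpha_1\frac v{z-1}\Big]-\frac12\sum_{i,j}V_{ij}\partial_{t_i}\partial_{t_j}+2\sum_{j=1}^mj\,t_j\,\partial[z^{j-1}v]\bigg)Z_R(f).
\]
The first two terms are the first line of \eqref{eq-W}, with $\partial_{t_j}$ in place of $p_j$. For any smooth function $g$ of the coefficients,
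\[
q(\partial)(t_jg)\big|_{t=0}=\frac{\partial q}{\partial p_j}(\partial)\,g\big|_{t=0},
\]
so the last term produces the second line of \eqref{eq-W}. Thus
\[
2R^k\,q(\partial)\,\wt q(\bar\partial)\,\partial_\epsilon\mathcal G_R(0,0)=(W_kq)(\partial)\,\wt q(\bar\partial)\,Z_R(0),
\]
and \eqref{eq-small} concludes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-ward}]
By \eqref{eq-dom} and \eqref{eq-local}, $Z_R(0)\to\E[D_\Phi(0,1)^s]\in(0,\infty)$. Write $q=\LL(q)+Hr$ as in \eqref{eq-decomp}. The polynomial $Hr$ is a finite sum of terms $W_kr_k$ with $k+\deg r_k\le\deg q$. So Proposition \ref{prop-approx} gives
\[
q(\partial)\,\wt q(\bar\partial)Z_R(0)=\LL(q)\,\wt q(\bar\partial)Z_R(0)+O(R^{-\zeta/2}).
\]
Now apply this with $(\wt q,1)$ in place of $(q,\wt q)$ and take complex conjugates. Since $Z_R$ is real, we get $\wt q(\bar\partial)Z_R(0)=\LL(\wt q)Z_R(0)+O(R^{-\zeta/2})$.
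\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moments}]
Integrability follows from \eqref{eq-moment-tail}. Apply Lemma \ref{lem-derivative} to the real and imaginary parts of $z^n$. We may differentiate under the expectation by \eqref{eq-dom} and the Lipschitz bound. Using \eqref{eq-moment-tail} on $E_R$, we obtain
\[
\partial_{t_n}Z_R(0)=a\,\E\big[D_\Phi(0,1)^s\mu(z^n)\big]+O(R^{-\zeta}).
\]
Theorem \ref{thm-ward} with $q=p_n$ and $\wt q=1$ gives $a\,\wh\E[\mu(z^n)]=\LL(p_n)$. This is the claim when $s\ne0$. For $s=0$, let $s\uparrow0$ and use Lemmas \ref{lem-moment-tail} and \ref{lem-algebra}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-transversal}]
Take $\alpha_0=\alpha_1=0$ and $s<0$, so that $\theta>2$. Let $x(z)=\re z-1/2$, $d(\tau)=D_{\Phi+\tau x}(0,1;B_R)$, and $\mathcal Z(\tau)=\E[d(\tau)^s]$.

Differentiation in $\tau$ acts on $Z_R$ as $\frac12(q(\partial)+q(\bar\partial))$ with $q=p_1-a/2$. Here $\LL(q)=0$. So Theorem \ref{thm-ward} and \eqref{eq-variance} give
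\begin{equation}\label{eq-second}
\lim_{R\to\infty}\frac{\mathcal Z''(0)}{\mathcal Z(0)}=\frac{a(m_1-m_2)}{S}.
\end{equation}
Off $E_R$, using $P$ as a competitor gives $\frac12(d(\tau)+d(-\tau))\le d(0)\,\mu(\cosh(\xi\tau x))$. On $E_R$, using near-minimal paths gives the same bound with $\cosh(2\xi\tau R)$ as the last factor. The function $y\mapsto y^s$ is convex and decreasing. Taking expectations, expanding to second order in $\tau$, and using \eqref{eq-moment-tail}, we get
\[
\mathcal Z''(0)\ge s\xi^2\,\E\big[D_\Phi(0,1)^s\mu(x^2)\big]-O(R^{-\zeta}).
\]
Since $a=\xi s<0$, comparison with \eqref{eq-second} yields $\wh\E[\mu(x^2)]\ge(m_1-m_2)/(\xi S)$. Let $s\uparrow0$. By Lemma \ref{lem-moment-tail},
\[
\E[\mu(x^2)]\ge\frac{Q}{2\xi(1+6Q^2)} .
\]
By Theorem \ref{thm-plain}, $\E[\mu(x^2)]-\E[\mu((\im z)^2)]=(1+2Q^2)/(4(1+6Q^2))$. Subtracting proves the corollary.
\end{proof}

\section{Conformal covariance in all phases}\label{sec-cov}

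In this section we prove Proposition \ref{prop-cov}. We follow the strategy of \cite{GM-coord}: first obtain a Lipschitz bound, then show that the best constant is at most $1$. Since the metric need not be continuous, we compare distances between small disks rather than points, and we attach paths to one another using short loops, as in \cite[Section 3]{DG}.

\subsection{Good annuli}

Let $h^\phi=h\circ\phi^{-1}+Q\log|(\phi^{-1})'|$, a GFF plus a continuous function on $V$. Let $\wt D$ be the pullback of $D_{h^\phi}$ to $U$. Fix an open set $U'$ with compact closure in $U$. It is enough to show that a.s.
\begin{equation}\label{eq-one-sided}
\len(\pi;\wt D)\le\len(\pi;D_h)\quad\text{for every path }\pi\text{ in }U'.
\end{equation}
Indeed, Weyl scaling extends this to a GFF plus a continuous function, and applying it to $\phi^{-1}$ then gives the reverse inequality.

Fix $\Lambda\ge1$ and a small $\eta>0$. For $z$ near $U'$ and small $r$, put
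\[
L=D_h(\text{across }\A_{2r,3r}(z)),\qquad\mathcal X=(z+\eta r\mathbb Z^2)\cap\A_{r,4r}(z).
\]
Let $F_r(z)$ be the event that the following three conditions hold.
\begin{itemize}
\item[(a)] The $D_h$-distance and the $\wt D$-distance around $\A_{4r,5r}(z)$ are both less than $\Lambda L$.
\item[(b)] For each $x\in\mathcal X$, $\ \wt D(\text{around }\A_{2\eta r,3\eta r}(x))<\eta^{-1/2}D_h(\text{across }\A_{2\eta r,3\eta r}(x))$.
\item[(c)] For all $x,y\in\mathcal X$,
\[
\wt D\big(B_{2\eta r}(x),B_{2\eta r}(y);\A_{r/3,6r}(z)\big)<D_h\big(B_{\eta r}(x),B_{\eta r}(y);\A_{r/2,5r}(z)\big)+\eta L .
\]
\end{itemize}
This event is determined by $h|_{\A_{r/3,6r}(z)}$ modulo additive constant.

\begin{lem}\label{lem-cover}
There is $\Lambda$ such that for each small enough $\eta$, a.s.\ the following holds for all small dyadic $\ep$. Every point of $U'$ lies in a disk $B_r(z)$ with $r\in[\ep^2,\ep]$ for which $F_r(z)$ occurs.
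\end{lem}

\begin{proof}
By affine covariance, $\mathbb P[F_r(z)]$ is the probability of $F_1(0)$ with $\phi$ replaced by
\[
\varphi=\frac{\phi(z+r\,\cdot)-\phi(z)}{r\phi'(z)} .
\]
As $r\to0$, $\varphi$ tends to the identity locally uniformly, uniformly for $z$ in compact subsets of $U$. Normalize the field by $h_{16}(0)=0$. Then $h^\varphi\to h$ as distributions on $B_8$. By Lemma \ref{lem-gauss}, the laws also converge in total variation. It follows that $\mathcal F(h^\varphi)\to\mathcal F(h)$ in probability for every measurable real functional $\mathcal F$ of the field on $B_8$. To see this, approximate $\mathcal F$ in probability by continuous cylinder functions.

For $\varphi$ close to the identity, each $\wt D$-distance around an annulus in (a) and (b) is at most the $D_{h^\varphi}$-distance around a fixed thinner annulus. The left side of (c) is at most $D_{h^\varphi}(B_\eta(x),B_\eta(y);\A_{1/2,5})$. These finitely many upper bounds converge in probability to their analogs for $h$.

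Given $p<1$, we can therefore choose $\Lambda$ to make (a) likely. Condition (b) is likely for small $\eta$, by Lemma \ref{lem-conc} and a union bound over $O(\eta^{-2})$ points. The probability of (c) tends to $1$. So $\mathbb P[F_r(z)]\ge p$ for all small $r$, uniformly in $z$.

By Lemma \ref{lem-annuli}, if $p$ is close enough to $1$, a given $z$ has probability $O(\ep^{10})$ of having no $r\in[\ep^2,\ep]$ for which $F_r(z)$ occurs. Take a union bound over $z\in\ep^2\mathbb Z^2$ near $U'$ and apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop-cov}}

Choose a whole-plane GFF plus a continuous function, $g$, which agrees with $h^\phi$ on a neighborhood of the closure of $\phi(U')$. Then $\wt d(z,w)=D_g(\phi(z),\phi(w))$ is lower semicontinuous, and it gives paths near $U'$ the same lengths as $\wt D$.

Let $C_*$ be the smallest constant such that $\len(\cdot\,;\wt D)\le C_*\len(\cdot\,;D_h)$ for paths in $U'$. To bound $C_*$ by a number $C$, it suffices to prove
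\begin{equation}\label{eq-geo-suffices}
\wt d(P(0),P(T))\le CT
\end{equation}
for every unit-speed $D_h$-geodesic $P:[0,T]\to U'$. This is because consecutive points of a fine partition of a rectifiable path in $U'$ are joined by geodesics in $U'$.

Fix such a geodesic and a small dyadic $\ep$. Let $t_0=0$. Given $t_j$, choose a disk $B_{r_j}(z_j)\ni P(t_j)$ as in Lemma \ref{lem-cover}. Let $t_{j+1}$ be the next time at which $P$ leaves $B_{4r_j}(z_j)$, and stop if there is none. This takes finitely many steps. Write $L_j$ for the corresponding value of $L$, so that $t_{j+1}-t_j\ge L_j$.

\medskip\noindent\emph{Step 1: $C_*$ is finite.} By (a), each segment $P([t_j,t_{j+1}])$ is surrounded by a Jordan loop of diameter at most $10\ep$ and $\wt D$-length at most $\Lambda L_j$. The domains enclosed by these loops have a connected union. Keep only the maximal domains. If two of these intersect, then so do their boundaries. Hence the remaining loops have a connected union, of total $\wt D$-length at most $\Lambda T$, which comes within $O(\ep)$ of both endpoints of $P$. Letting $\ep\to0$ and using lower semicontinuity gives \eqref{eq-geo-suffices} with $C=\Lambda$.

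\medskip\noindent\emph{Step 2: a good portion of each segment.} Consider an index $j$ such that both endpoints of $P$ lie outside $B_{5r_j}(z_j)$, and drop $j$ from $r_j,z_j,L_j$. The geodesic meets every loop around $\A_{4r,5r}(z)$ before $t_j$ and after $t_{j+1}$. By (a),
\begin{equation}\label{eq-fraction}
t_{j+1}-t_j\le\Lambda L .
\end{equation}
Consider the last crossing of $\A_{r,4r}(z)$ during $[t_j,t_{j+1}]$. Before reaching $\partial B_{2r}(z)$, it visits at least $1/(20\eta)$ disks $B_{\eta r}(x)$, $x\in\mathcal X$, for which the disks $B_{3\eta r}(x)$ are disjoint and contained in $\A_{r,2r}(z)$. By \eqref{eq-fraction}, for one of them the $D_h$-distance across $\A_{2\eta r,3\eta r}(x)$ is at most $20\eta\Lambda L$. By (b), there is a loop $\pi_x$ around this annulus of $\wt D$-length at most $20\eta^{1/2}\Lambda L$. In the same way, the part of the crossing after its last visit to $\partial B_{3r}(z)$ provides $y\in\mathcal X$ and a loop $\pi_y$.

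Let $\sigma$ be the first time that the crossing hits $\pi_x$, and $\tau$ the last time that it hits $\pi_y$. Between these times it visits $B_{\eta r}(x)$ and $B_{\eta r}(y)$, so $\tau-\sigma\ge L$. By (c), some path of $\wt D$-length at most $\tau-\sigma+\eta L$ joins $B_{2\eta r}(x)$ to $B_{2\eta r}(y)$. This path meets both loops. With $\delta=50\Lambda\eta^{1/2}$, we conclude that
\begin{equation}\label{eq-good}
\wt d(P(\sigma),P(\tau))\le(1+\delta)(\tau-\sigma),\qquad\tau-\sigma\ge\Lambda^{-1}(t_{j+1}-t_j).
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} Suppose that $C_*>1+\delta$. Use \eqref{eq-good} on the intervals $[\sigma,\tau]$, and the constant $C_*$ on the rest of $[0,T]$. At times not covered by an index from Step 2, $P$ is within $10\ep$ of an endpoint. The measure of this set of times tends to $0$ with $\ep$, since $P$ is injective. Hence \eqref{eq-geo-suffices} holds with
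\[
C=C_*-\Lambda^{-1}(C_*-1-\delta)<C_*,
\]
contradicting the definition of $C_*$. So $C_*\le1+\delta$. Letting $\eta\to0$ along a sequence proves \eqref{eq-one-sided}. \qed

\begin{thebibliography}{99}

\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake and J. Shiraishi. Collective field theory, Calogero--Sutherland model and generalized matrix models. \emph{Phys. Lett. B} 347, 1995.

\bibitem{BPZ} A. Belavin, A. Polyakov and A. Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. \emph{Nuclear Phys. B} 241, 1984.

\bibitem{BK} M. Bhatia and K. Kavvadias. Uniformity of extremal behaviour along geodesics in Liouville quantum gravity. arXiv:2608.22693.

\bibitem{Cai} C. Cai. Closed response calculus and joint densities for the Liouville quantum gravity metric. arXiv:2609.27861.

\bibitem{CC} C. Cardoso-Perell\'o and A. Contreras-Hip. Improved bounds for the Hausdorff dimension of Liouville quantum gravity. arXiv:2612.08222.

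\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.

\bibitem{DG} J. Ding and E. Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. arXiv:2110.00177.

\bibitem{FG} Z. Fan and S. Goswami. Roughness of geodesics in Liouville quantum gravity. arXiv:2205.00676.

\bibitem{FW} R. Friedrich and W. Werner. Conformal restriction, highest-weight representations and SLE. \emph{Comm. Math. Phys.} 243, 2003.

\bibitem{FLD} Y. Fyodorov and P. Le Doussal. Moments of the position of the maximum for GUE characteristic polynomials and for log-correlated Gaussian processes. arXiv:1511.04258.

\bibitem{GM-conf} E. Gwynne and J. Miller. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. arXiv:1905.00381.

\bibitem{GM-unique} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

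\bibitem{GM-coord} E. Gwynne and J. Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. arXiv:1905.00384.

\bibitem{KM} N.-G. Kang and N. Makarov. Gaussian free field and conformal field theory. arXiv:1101.1024.

\bibitem{KRV-ward} A. Kupiainen, R. Rhodes and V. Vargas. Local conformal structure of Liouville quantum gravity. arXiv:1512.01802.

\bibitem{KRV-dozz} A. Kupiainen, R. Rhodes and V. Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191, 2020.

\bibitem{MQ} J. Miller and W. Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields} 177, 2020.

\bibitem{Pfe} J. Pfeffer. Weak Liouville quantum gravity metrics with matter central charge $\mathbf c\in(-\infty,25)$. arXiv:2104.04020.

\bibitem{RZ} G. Remy and T. Zhu. The distribution of Gaussian multiplicative chaos on the unit interval. arXiv:1804.02942.

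\end{thebibliography}
\end{document}
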